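\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\SA}{\mathsf{SA}}
\newcommand{\ISA}{\mathsf{ISA}}
\newcommand{\src}{\mathsf{src}}
\newcommand{\jump}{\mathsf{jump}}
\newcommand{\rank}{\mathsf{rank}}
\newcommand{\select}{\mathsf{select}}
\newcommand{\cnt}{\mathsf{count}}
\newcommand{\pick}{\mathsf{pick}}
\newcommand{\low}{\mathsf{low}}

\title{Suffix Arrays in the Space of Any Grammar or LZ-End Parse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study suffix array queries on a compressed text of length $n$. A grammar of size $g$ is known to support access to the text in $O(g)$ words and polylogarithmic time, whereas the smallest known suffix array with polylogarithmic query time can be larger by a factor $\Theta(\lg n)$. We close this gap. Given any grammar of size $g$, even with run-length rules, we answer suffix array and inverse suffix array queries with $O(g)$ words in worst-case time $O(\lg^{13+\epsilon} n)$, for any constant $\epsilon>0$. Given any LZ-End parse with $z_e$ phrases, we answer them with $O(z_e)$ words in polylogarithmic time. Both results follow from a theorem on macro schemes: $b$ phrases of height $h$ yield $O(b)$ words and time $O((h+\lg n)^{4+\epsilon}\lg^9 n)$. We count occurrences by adding up the weights of points on a grid, as Navarro did for grammars. Our grids have more points than we have words, so their coordinates and weights are recomputed when needed.
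\end{abstract}

\section{Introduction}

The suffix array $\SA$ of a text $T[0,n)$ lists the starting positions of its suffixes in lexicographic order \cite{MM93}. Together with its inverse permutation $\ISA$, it underlies pattern matching, the Burrows--Wheeler transform and suffix tree navigation. A compressed text that can deliver any cell of $\SA$ and $\ISA$ can therefore run a large body of string algorithms without being decompressed.

In this paper we ask whether these two queries need more space than plain access to $T$. They cannot need much less, since $T[i]$ follows from $\ISA[i]$ and the symbol frequencies. For statistically compressed texts, the two spaces have long been known to be of the same order \cite{GGV03}. For repetitive texts, which are stored with dictionary compressors \cite{Nav21}, the answer has been incomplete.

\subsection{Measuring the space}

Access in polylogarithmic time, within space proportional to the compressed size, is available for
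\begin{itemize}
\item grammars \cite{BLRSSW15,GJL21} and run-length grammars \cite{NOU22};
\item LZ-End parses \cite{KN13,KS22,BG26};
\item Lempel--Ziv-like parses of polylogarithmic height \cite{BFHMP24,LMN24}.
\end{itemize}
To our knowledge, it was open for each of these formats whether $\SA$ or $\ISA$ can be supported in the same space and polylogarithmic time.

The best previous space bound is that of the $\delta$-SA of Kempa and Kociumaka \cite{KK23}. Let $\sigma$ be the alphabet size and $\delta=\max_\ell d_\ell/\ell$, where $T$ has $d_\ell$ distinct substrings of length $\ell$. The $\delta$-SA answers both queries in time $O(\lg^{4+\epsilon}n)$ with $O(S_\delta)$ words, where
\[ S_\delta=\delta\lg\frac{n\lg\sigma}{\delta\lg n}. \]
This is optimal for the worst text with given $n$, $\sigma$ and $\delta$, but not for every text. Every text has a run-length grammar of size $O(S_\delta)$ \cite{KNP23,KK23}, and some have much smaller ones. For example, concatenate all the prefixes of a string of $m$ distinct symbols. The result has a grammar of size $O(m)$, while $n=\Theta(m^2)$, $\delta=\Theta(m)$ and $S_\delta=\Theta(m\lg m)$.

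\subsection{Our contributions}

We answer the question affirmatively for all the formats above. We work with macro schemes \cite{SS82}, which cut $T$ into phrases that are either explicit symbols or copies of other parts of $T$. The height of a scheme is the largest number of references followed to decode a symbol. Given a scheme with $b$ phrases and height $h$, and writing $H=h+\lg n$, our index
\begin{enumerate}
\item occupies $O(b)$ words, and
\item computes a cell of $\SA$ in time $O(H^{4+\epsilon}\lg^9 n)$ and a cell of $\ISA$ in time $O(H^{4+\epsilon}\lg^8 n)$, for any constant $\epsilon>0$.
\end{enumerate}
This is Theorem~\ref{thm:main}. The gain over the $\delta$-SA is in space only: our queries are slower, and our construction takes time polynomial in $n$ rather than in the compressed size.

Our starting point is Navarro's counting index \cite{Nav19}. It weights each point of a grid by the number of copies it stands for, and adds up the weights in a rectangle instead of visiting the occurrences. To save space it keeps only sampled partial sums, and recovers one by one the few points between samples. Suffix array queries call for such grids at $\lg n$ scales, with $O(b\lg n)$ points overall. We can thus spend only $O(1)$ \emph{bits} per point. Three ingredients make that enough.
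\begin{itemize}
\item We allow negative weights. The weights of all scales then become values of one function, which we represent in $O(b)$ words (Section~\ref{sec:weights}).
\item We store a hierarchy of locally consistent text positions in $O(1)$ bits per phrase and scale. It provides the coordinates (Section~\ref{sec:positions}).
\item We find the points between two samples by function inversion (Section~\ref{sec:grids}).
\end{itemize}

\paragraph*{Extensions}
Any run-length grammar of size $g$ yields a suffix array of $O(g)$ words (Theorem~\ref{thm:grammar}). With a smallest such grammar, the space is always $O(S_\delta)$ and sometimes $O(S_\delta/\lg n)$. We also turn any LZ-End parse into a scheme of proportional size and height $O(\lg^3 n)$, which yields a suffix array in LZ-End space (Theorem~\ref{thm:lzend}). Suffix tree navigation follows within the same spaces.

\section{Related work}

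Gagie et al.\ \cite{GNP20} support $\SA$ and $\ISA$ in $O(r\lg(n/r))$ words, where $r$ is the number of runs in the Burrows--Wheeler transform. The $\delta$-SA \cite{KK23} improved that space and is the closest work to ours. We take from it the outline of a query: double the known prefix of the suffix, use weighted range queries around synchronizing positions, and treat periodic prefixes by counting with modular constraints. The $\delta$-SA stores its points explicitly at every scale, which is the cost we remove. Both queries need $\Omega(\lg n/\lg\lg n)$ time within $\delta\lg^{O(1)}n$ space \cite{KK26}.

Navarro's weighted grid \cite{Nav19} was combined with locally consistent parsing by Christiansen et al.\ \cite{CEKNP21}, and extended to arbitrary run-length grammars by Navarro and Pacheco \cite{NP25}. On an arbitrary grammar these indexes try every cut of the pattern. That is too slow to rank a suffix, whose length may be $\Theta(n)$.

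Function inversion \cite{Hel80,FN99} has been applied to substring search \cite{CK19,BBM26} and to range searching on implicit point sets \cite{ACDI23}. Our Lemma~\ref{lem:grid} is a weighted structure of the latter kind. Thankachan \cite{Tha26} answers $\SA$ and $\ISA$ queries in time $\tilde O(\tau^3)$ with $O(n/\tau)$ words on top of the text. For polylogarithmic time this is $n/\lg^{O(1)}n$ words, however repetitive the text is.

\section{Basic Concepts}

\subsection{Strings and periods}

We use a RAM with words of $\Theta(\lg n)$ bits, and symbols are nonnegative integers bounded by $n^{O(1)}$. The symbol $T[n-1]=\$=0$ appears nowhere else in $T[0,n)$; appending it adds $O(1)$ to the size of a grammar or parse. We set $T[i]=\$$ for $i\notin[0,n)$, and use only positions and lengths of magnitude $O(n)$.

A string $U$ has period $p$ if $U[i]=U[i+p]$ whenever both are defined. We use the following consequence of the theorem of Fine and Wilf \cite{FW65}, which we call the \emph{overlap rule}. If two fragments of $T$ with smallest periods $p$ and $p'$ share at least $p+p'$ positions, then $p=p'$, and this is the smallest period of their union.

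On bitvectors we need rank and select only in $O(\lg n)$ time. One counter every $\lg n$ bits achieves this with a constant factor in space.

\subsection{Macro schemes}

A macro scheme partitions $[0,n)$ into $b$ intervals called phrases. A phrase $[s,e)$ is either \emph{explicit}, of length one with its symbol stored, or a \emph{copy}. A copy has a shift $\Delta\ne0$ such that $[s+\Delta,e+\Delta)\subseteq[0,n)$ and $T[s,e)=T[s+\Delta,e+\Delta)$. For $q$ in a copy let $\src(q)=q+\Delta$. Iterating $\src$ from any position must reach an explicit phrase.

If $\Delta<0$, then $T[s-p,e)$ has period $p=-\Delta$, so we can leave the phrase in one step. We define
\[
\jump(q)=\begin{cases} s-p+((q-s)\bmod p) & \text{if } \Delta=-p<0,\\ q+\Delta & \text{if } \Delta>0.\end{cases}
\]
The \emph{height} $h$ is the maximum number of jumps from a position to an explicit phrase. The \emph{boundaries} are the phrase starts and $n$. We find the phrase of a position in time $O(\lg\lg n)$ with $O(b)$ words \cite{Wil83}. The next lemma collects standard techniques.

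\begin{lemma}\label{lem:basic}
With $O(b)$ words we can
\begin{enumerate}
\item[(a)] in time $O(H\lg n)$, read a symbol, or map a fragment $T[i,i+m)$ to an equal fragment $T[i',i'+m)$ and a boundary $\beta\in[i',i'+m]$;
\item[(b)] in time $O(H\lg^2 n)$, find the longest common prefix or suffix of two fragments, and hence compare them.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) A symbol is read by following jumps. If $[i,i+m]$ contains no boundary, the fragment lies either outside the text, where we take $i'=n$, or inside a copy. In the second case, replacing $i$ by $\jump(i)$ preserves its content, and this can be repeated at most $h$ times.

(b) Let $\phi(i)=\sum_{0\le q<i}T[q]\xi^q \bmod P$ \cite{KR87}. Take a prime $P=n^{O(1)}$ larger than all symbols and a nonzero $\xi$ for which no two different fragments of equal length have the same fingerprint. There are only $O(n^4)$ bad values of $\xi$. We store $\phi$ at the boundaries and at each $s+\Delta$. For $i$ in a copy, $T[s,i)$ is $T[s+\Delta,\jump(i))$, preceded by some repetitions of $T[s+\Delta,s)$ if $\Delta<0$. So $\phi(i)$ follows from $\phi(\jump(i))$ with $O(1)$ modular powers and geometric sums, in time $O(\lg n)$. Equality of fragments is thus tested in time $O(H\lg n)$, and we binary search on the length.
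\end{proof}

\subsection{Function inversion}

We need a version of Hellman's tradeoff \cite{Hel80,FN99} that lists all the preimages in worst-case time. We prove it in Appendix~\ref{app:invert}, using Oechslin's rainbow chains \cite{Oec03}.

\begin{lemma}\label{lem:invert}
Let $f:[0,N)\to[0,N)$ be computable in time $t_f\ge\lg N$, and let every value have at most $K$ preimages, where $K\ge4$. With $O(N/K)$ words we can list any $f^{-1}(y)$ in time $O((K\lg K)^3t_f)$.
\end{lemma}

\subsection{Locally consistent marks}

We also need nested sets of positions in the style of synchronizing sets \cite{KK19,KRRW24}. Throughout the paper, \emph{level} $k\in[0,\lceil\lg n\rceil]$ has scale $\tau=2^k$. The following lemma is proved in Appendix~\ref{app:marks}.

\begin{lemma}\label{lem:marks}
There are random sets of \emph{marks} $\mathbb Z=M_0\supseteq M_1\supseteq\cdots$ for which (a)--(c) always hold and (d) holds:
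\begin{enumerate}
\item[(a)] Whether $x\in M_k$ is determined by $T[x-\tau,x+\tau)$.
\item[(b)] If $j-i\ge\tau$ and $M_k\cap[i,j)=\emptyset$, then $T[i,j)$ has a period at most $\tau/4$.
\item[(c)] Among the rotations of each primitive string, one is designated as the \emph{root}. If $T[x-\tau,x+\tau)$ has smallest period $p$ and $2p\le\tau<4p$, then $x\in M_k$ iff $T[x,x+p)$ is a root.
\item[(d)] Any fixed interval of length $\tau$ contains $O(1)$ elements of $M_k$ in expectation.
\end{enumerate}
\end{lemma}

\section{Our Suffix Array Index}

We first show how to query a grid whose points can be computed but not stored. We then show how to compute the weights and the positions of our points, and finally assemble the index.

\subsection{Grids without their points}\label{sec:grids}

Consider $N\le n^{O(1)}$ points numbered from $0$. Their coordinates belong to two totally ordered sets, have descriptions of $O(1)$ words, and are compared in time $t_c\ge1$. From the number of a point we can compute its coordinates in time $t_p\ge t_c\lg n$, and its weight, an $O(\lg n)$-bit signed integer, in time $t_w$. A query rectangle is a product of two intervals. We assume that a coordinate can be placed before, inside or after each interval in time $O(t_c)$.

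\begin{lemma}\label{lem:grid}
For any $K\ge4$, a structure of $O((N/K)\lg n)$ words supports the following in time $O(((K\lg K)^3t_p+Kt_w)\lg n)$: add up the weights in a rectangle, return some point of a nonempty rectangle, and return the point of a given rank in vertical order.
\end{lemma}
\begin{proof}
If $N\le K$ we store nothing and scan the points. Otherwise, breaking ties by point number, we repeatedly halve the points by vertical order. We stop at the first depth where all nodes have at most $K$ points. Each node stores its size and its lowest and highest points. Its points, in horizontal order, are cut into \emph{buckets} of $K$ points, the last possibly smaller. For each bucket we store its first point and the total weight of the earlier buckets of the node. These are the sampled sums of \cite{Nav19}, and take $O(N/K)$ words per depth.

For each depth, let $f$ map a point number to the number of its bucket at that depth. We evaluate $f$ in time $O(t_p)$ by computing the coordinates, descending the tree, and binary searching the buckets of a node. Each value has at most $K$ preimages. By Lemma~\ref{lem:invert}, another $O(N/K)$ words per depth let us list any bucket, with its weights, in time $O((K\lg K)^3t_p+Kt_w)$.

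The vertical side of a rectangle is covered by $O(\lg n)$ nodes lying inside it and at most two more leaves. In each of these nodes, the horizontal side spans a range of whole buckets and parts of at most two others. We use the stored sums and first points for the whole buckets. We list the others, as well as the two leaves, each of which is a single bucket. This answers the first two queries. For the third, we descend by sizes to a leaf, list it and sort it.
\end{proof}

\paragraph*{Progression sums}
Suppose now that each point has a \emph{class} $\kappa$, which determines a modulus $p$, an integer \emph{length} $D\ge0$, and a weight $w$. Define
\[
G(\kappa,d)=\sum_{\text{points of class }\kappa} w\cdot\bigl|\{d'\in[0,\min(d,D)]: d'\equiv d \pmod p\}\bigr|,
\]
which is zero for $d<0$. For $d\ge0$, a point with $D\ge d$ contributes $w(\lfloor d/p\rfloor+1)$. A point with $D<d$ contributes $w\lfloor D/p\rfloor$, plus $w$ if $D\bmod p\ge d\bmod p$. We use coordinates $(\kappa,D)$ and $D\bmod p$, and build Lemma~\ref{lem:grid} for the weights $w$ and for the weights $w\lfloor D/p\rfloor$. Three rectangle sums then give $G$, within the bounds of that lemma.

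\subsection{Weights}\label{sec:weights}

In a grammar, the weight of a point is the number of times its rule is used. In a macro scheme, a source may include only part of the surroundings of a position, so the number of copies of those surroundings changes with the scale. We avoid this dependence by using signed weights.

Let $c(q)$ be the number of positions whose $\src$-chain visits $q$, including $q$ itself. Fix a radius $\rho\ge1$. In a phrase $[s,e)$, the positions $q$ with $[q-\rho,q+\rho)\not\subseteq[s,e)$ split into at most two intervals of length at most $\rho$. We call them \emph{positive zones}, and give $q$ weight $c(q)$ there. If the phrase is a copy, the same intervals shifted by $\Delta$ are its \emph{negative zones}, where $q+\Delta$ has weight $-c(q)$. There are at most $4b$ zones. They may overlap, and a position has a separate weight $w_Z(x)$ in each zone $Z$ containing it.

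\begin{lemma}\label{lem:zones}
If the integer $F(x)$ is determined by $T[x-\rho,x+\rho)$, then
\[ \sum_{x\in[0,n)}F(x)=\sum_{Z}\sum_{x\in Z}w_Z(x)F(x). \]
\end{lemma}
\begin{proof}
Read $F(\src(q))$ as $0$ when $q$ is explicit. Each $F(x)$ is the telescoping sum of $F(q)-F(\src(q))$ over the chain of $x$. So the left side equals $\sum_q c(q)(F(q)-F(\src(q)))$. The term of $q$ vanishes if $[q-\rho,q+\rho)$ lies inside a phrase, and the other terms form the right side.
\end{proof}

The function $c$ does not depend on $\rho$, so a single representation serves all scales.

\begin{lemma}\label{lem:copies}
With $O(b)$ words we can compute any $c(q)$ in time $O(H^{4+\epsilon}\lg^4n)$.
\end{lemma}
\begin{proof}
Let $\hat c(q)$ count the positions whose $\jump$-chain visits $q$, so that $\hat c(q)=1+\sum_{\jump(q')=q}\hat c(q')$. Let $\nabla(q)=\hat c(q)-\hat c(q-1)$, with $\hat c(-1)=0$. Let $\Gamma\subseteq[0,n)$ contain every phrase start and, for every copy $[s,e)$, the positions $\jump(s)$ and $\jump(e-1)+1$ (the latter if it is below $n$). Then $|\Gamma|\le3b$.

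For $q\notin\Gamma$, the map $q'\mapsto q'-1$ is a bijection from $\jump^{-1}(q)$ to $\jump^{-1}(q-1)$. Indeed, suppose $\jump(q')=q$. Then $\jump(q'-1)=q-1$ unless $q'$ starts its phrase or the modulus wraps just before $q'$, and both exceptions give $q=\jump(s)$. Conversely, suppose $\jump(q'')=q-1$. Then $\jump(q''+1)=q$ unless $q''$ ends its phrase or the modulus wraps just after $q''$, which give $q=\jump(e-1)+1$ and $q=s$, respectively. Therefore
\[ \nabla(q)=\sum_{\jump(q')=q}\nabla(q')\qquad\text{for all } q\notin\Gamma. \]
Unrolling this recurrence, $\nabla(q)$ is the sum of $\nabla(\gamma)$ over those $\gamma\in\Gamma$ whose $\jump$-chain reaches $q$ without meeting $\Gamma$ again.

We store $\Gamma$ with predecessor search, and $\hat c$ and $\nabla$ on it. For each $\gamma\in\Gamma$ and $j\in[0,h]$ we define a \emph{charge}, which is not stored.
\begin{itemize}
\item For $j=0$ it sits at $\gamma$. It weighs $\hat c(\gamma)$ if $\gamma$ starts a phrase, and $\nabla(\gamma)$ otherwise.
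\item For $j>0$ it sits at $\jump^j(\gamma)$ and weighs $\nabla(\gamma)$, provided these $j$ jumps exist and none lands in $\Gamma$. Otherwise it sits at $\gamma$ and weighs $0$.
\end{itemize}
The charges at a phrase start $s$ add up to $\hat c(s)$, and those at any other position $v$ add up to $\nabla(v)$. So for $q$ in a phrase $[s,e)$, $\hat c(q)$ is the total charge in $[s,q]$.

Give each phrase the modulus $p=-\Delta$ if it is a copy with $\Delta<0$, and $p=n$ otherwise. A $\src$-chain visits $q$ iff the $\jump$-chain with the same origin visits some $q'\in[q,e)$ with $q'\equiv q\pmod p$. This $q'$ is unique, because no $\src$-chain visits $q$ twice. Thus $c(q)$ is the sum of $\hat c(q')$ over these positions $q'$, and a charge at $v\in[s,e)$ is counted once for each such $q'\ge v$. Give that charge its phrase as class and $D=e-1-v$ as length. Substituting $d'=e-1-q'$ shows that
\[ c(q)=G([s,e),\,e-1-q). \]

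There are $N\le3b(h+1)$ charges, with $t_c=O(1)$ and $t_p,t_w=O(H\lg\lg n)$. For $K=\Theta(H\lg n)$, progression sums take $O(b)$ words and time $O(H^4\lg^4n\lg^4H)$.
\end{proof}

\subsection{Positions}\label{sec:positions}

Writing down the marks near every boundary at every level would take $O(b\lg n)$ words. Instead we record only which marks survive from one level to the next. We move between levels as in a block tree \cite{BCG21}, and track ranks as in a wavelet tree \cite{GGV03}.

\begin{lemma}\label{lem:store}
With $O(b)$ expected words, given $k$ and an interval of length $O(\tau)$, we can count the elements of $M_k$ in the interval, or return the $j$th of them, in time $O(H\lg^2n)$.
\end{lemma}
\begin{proof}
For a boundary $\beta$ let $Q_k(\beta)=M_k\cap[\beta-2\tau,\beta+2\tau)$. Call any interval $[i,i+\tau)$ a \emph{block}. Applying Lemma~\ref{lem:basic}(a) to $T[i-\tau,i+2\tau)$ gives a boundary $\beta'$ and an \emph{image} $[i',i'+\tau)\subseteq[\beta'-2\tau,\beta'+2\tau)$. By Lemma~\ref{lem:marks}(a), the block and its image have level-$k$ marks at the same offsets. A query interval is covered by $O(1)$ blocks. So it suffices to support $\rank_k(\beta,y)$, the number of elements of $Q_k(\beta)$ below $y$, and $\select_k(\beta,j)$, its $j$th element. Both are trivial for $k=0$.

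The interval defining $Q_{k+1}(\beta)$ consists of eight blocks of level $k$. For each, with $i$, $i'$ and $\beta'$ as above, we store one bit per element $x'$ of $Q_k(\beta')$. The bit is $1$ iff $x'$ lies in the image and $x'+i-i'\in M_{k+1}$. Since $M_{k+1}\subseteq M_k$, the $1$s of the eight bitvectors correspond, in order, to the elements of $Q_{k+1}(\beta)$.

If the $j$th $1$ is bit $j'$ of the bitvector of some block, then
\[ \select_{k+1}(\beta,j)=\select_k(\beta',j')+i-i'. \]
If $y$ lies in one of the blocks, $\rank_{k+1}(\beta,y)$ is the number of $1$s of the earlier blocks plus the number of $1$s among the first $\rank_k(\beta',y-i+i')$ bits of this block. For $y$ outside the blocks it is zero or the total number of $1$s. The values $i'$ and $\beta'$ are recomputed, not stored. Each operation thus spends $O(H\lg n)$ time and makes at most one call to the level below.

The boundaries $\beta'$ do not depend on the random marks. By Lemma~\ref{lem:marks}(d), each of the $O(b\lg n)$ bitvectors has expected length $O(1)$. We concatenate them and write their lengths in unary in another bitvector, for $O(b\lg n)$ expected bits in total.
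\end{proof}

\begin{lemma}\label{lem:period}
In time $O(H\lg^3n)$ we can decide whether $T[i,i+3\tau)$ has a period at most $\tau/4$ and, if so, find its smallest period $p$ and an occurrence of its root of length $p$.
\end{lemma}
\begin{proof}
For $j=0,1,\ldots,k$, take the first two elements of $M_j$ in $[i+\tau,i+\tau+2^j)$, if they exist, and let $p'$ be their distance. Stop if $p'\le\tau/4$, $2p'\le2^j<4p'$, and $p'$ is a period of the fragment.

Suppose the smallest period is $p\le\tau/4$. By Lemma~\ref{lem:marks}(c), the level with $2p\le2^j<4p$ passes the test with $p'=p$, and its first mark starts the root. No lower level passes, since it would give a period below $p$. If $p>\tau/4$, no level passes.
\end{proof}

\subsection{Structure}\label{sec:structure}

Fix a level $k$ and let $\rho=13\tau$. The \emph{left context} of $x$ is the reverse of $T[x-\rho,x)$, and its \emph{right context} is $T[x,x+\rho)$. We define four kinds of \emph{anchors} $x\in[0,n)$, each determined by the two contexts.
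\begin{itemize}
\item \emph{Marks}: $x\in M_k$.
\item \emph{Run starts}: $T[x,x+4\tau)$ has smallest period $p\le\tau/4$, and $T[x-1]\ne T[x-1+p]$.
\item \emph{Low run ends}: $T[x-4\tau,x)$ has smallest period $p\le\tau/4$, and $T[x]<T[x-p]$.
\item \emph{High run ends}: the same, with $T[x]>T[x-p]$.
\end{itemize}
An interval $[i,i+\tau)$ contains at most one run end. By the overlap rule, its $p$ is the smallest period of $T[i-3\tau,i)$, and it is the first position from $i$ on where that period breaks. Run starts are symmetric, using $T[i+\tau,i+4\tau)$. So Lemmas~\ref{lem:basic}, \ref{lem:store} and \ref{lem:period} give the $j$th anchor of any kind in a zone in time $O(H\lg^3n)$.

For each kind we create a point for every pair $(Z,x)$, where $Z$ is a zone of radius $\rho$ and $x\in Z$ is an anchor of that kind. Its weight is $w_Z(x)$. Points are numbered zone by zone, and we store the number of points of each zone in unary. From the number of a point we can then recover $Z$ and $x$. The \emph{context grid} of the kind is the structure of Lemma~\ref{lem:grid} on these points. The left context is the horizontal coordinate and the right context is the vertical one, both in lexicographic order and both described by $x$.

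A run end $x$ with period $p$ has three more attributes, also determined by its contexts:
\begin{itemize}
\item the root $R$ of $T[x-4\tau,x)$;
\item the \emph{tail} $\theta\in[0,p)$ such that $T[x-\theta-p,x-\theta)=R$;
\item the length $D=\lambda-\theta$, where $\lambda$ is the length of the longest suffix of $T[x-\rho,x)$ with period $p$.
\end{itemize}
They are computed in time $O(H\lg^3n)$. For the low run ends we add progression sums with class $R$, modulus $|R|$ and length $D$. We also add a \emph{run grid}, with horizontal coordinate $(R,D)$ and vertical coordinate $(\theta,\text{right context})$. We do the same for the high run ends, except that their run grid orders right contexts decreasingly. All these structures use $K=\Theta(\lg^2n)$.

By Lemma~\ref{lem:zones}, a rectangle sum is exactly the number of anchors of that kind in $[0,n)$ whose coordinates lie in the rectangle. Likewise, $G$ returns the value it would have if every run end of that kind in $[0,n)$ were a point of weight one.

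We can also \emph{select} in a rectangle, that is, find an anchor in it whose vertical coordinate is the $r$th smallest, counted with multiplicity. Let $W(v)$ be the weight of the part of the rectangle with vertical coordinate at most $v$. It counts anchors, so it is nondecreasing despite the signed weights, and it changes only at coordinates of points. A binary search on vertical ranks finds the least $v$ with $W(v)\ge r$. The part of the rectangle with coordinate exactly $v$ has positive weight, so it contains a point, and we return the anchor of that point. This takes $O(\lg n)$ grid queries.

\subsection{Suffix array queries}\label{sec:queries}

A query runs in rounds $k=0,1,\ldots$. Before round $k$ we know the first $\ell$ symbols $X$ of the suffix of interest, where $\ell=0$ for $k=0$ and $\ell=6\tau$ otherwise. An \emph{occurrence} is a position $j\in[0,n)$ with $T[j,j+\ell)=X$. We hold one occurrence $i$, and the interval of $\SA$ containing all $m$ occurrences. If $m=1$, then $i$ is the position of the suffix and the interval is its rank, so we are done. This happens at the latest when $\ell\ge n$. If $m>1$, then $X$ does not contain $\$$.

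Let $L=12\tau$, and call $T[j,j+L)$ the \emph{extension} of an occurrence $j$. The round advances from length $\ell$ to length $L$ with two operations.
\begin{itemize}
\item $\cnt(j)$ returns how many occurrences have an extension smaller than that of $j$, and how many have one smaller or equal.
\item $\pick(r)$ returns an occurrence whose extension is the $r$th smallest, counted with multiplicity.
\end{itemize}
For $\ISA[j]$ we keep $i=j$ and narrow the interval with $\cnt(j)$. For a cell of $\SA$ that is the $r$th of the current interval, we set $i\gets\pick(r)$ and narrow the interval with $\cnt(i)$.

We first look for an offset $o$ such that $j+o$ is an anchor of one fixed kind for every occurrence $j$. For $k=0$ we take $o=0$, since all positions are marks. For $k>0$, any mark in $[i+\tau,i+5\tau)$ will do, by Lemma~\ref{lem:marks}(a). If there is none, then $T[i+\tau,i+5\tau)$ has smallest period $p\le\tau/4$ by Lemma~\ref{lem:marks}(b). We find $p$ and extend the period in both directions. If it breaks inside $X$, we obtain a run start or a run end whose definition involves only symbols of $X$, and this gives $o$. Otherwise the whole of $X$ has period $p$.

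\paragraph*{Anchored prefixes}
Suppose $o$ was found. The map $j\mapsto j+o$ is a bijection from the occurrences to the anchors of that kind whose left context starts with the reverse of $X[0,o)$ and whose right context starts with $X[o,\ell)$. These conditions define a rectangle of the context grid. The extension of an occurrence is $X[0,o)$ followed by the first $L-o\le\rho$ symbols of the right context, so vertical order sorts the extensions. Hence $\cnt$ takes two rectangle sums and $\pick$ takes one selection.

\paragraph*{Periodic prefixes}
Suppose now that $X$ has smallest period $p\le\tau/4$, and that its root $R$ occurs at offset $a\in[0,p)$. For an occurrence $j$, let $x\ge j+\ell$ be the first position with $T[x]\ne T[x-p]$. Because of the sentinel, $x<n$, so $x$ is a run end with root $R$. Call $x-j$ the \emph{reach} of $j$, and call $j$ low or high as $x$ is.

In suffix order, the low occurrences come first, by increasing reach, and the high ones follow, by decreasing reach. Ties are decided by the text from $x$ on. Call $j$ \emph{near} if its reach is at most $\rho$, and \emph{far} otherwise. The order is then: near low, far, near high. We describe how to count and select near low occurrences. The near high ones are handled identically, counting from the right end of the interval.

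A \emph{candidate} is a pair $(x,d)$, where $x$ is a low run end with root $R$, $0\le d\le D$, and $d\equiv a\pmod p$. It stands for the position $j=x-\theta-d$. The string $T[j,x)$ has length $d+\theta\le\rho$ and follows the same periodic pattern as $X$. Hence the near low occurrences correspond exactly to the candidates with $d+\theta\ge\ell$, and $d+\theta$ is their reach.

Sort the candidates by $(d,\theta,\text{right context})$. All values $d$ are congruent modulo $p$ and $\theta<p$, so this sorts them by $d+\theta$ first. The candidates that are not occurrences thus come first, and the others follow in order of extension.

Take any $u\ge\ell$ and write it uniquely as $u=d_0+\theta_0$, with $d_0\equiv a\pmod p$ and $0\le\theta_0<p$. The number of candidates with $d+\theta<u$ is
\begin{equation}\label{eq:cand}
G(R,d_0-p)+\bigl|\{\text{low run ends with root } R,\ D\ge d_0,\ \theta<\theta_0\}\bigr|.
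\end{equation}
The second term is a rectangle sum in the run grid. By enlarging the vertical side of that rectangle, we can also include the candidates with $d+\theta=u$ whose right context lies below a given bound. Subtracting (\ref{eq:cand}) for $u=\ell$ turns these counts of candidates into counts of near low occurrences. In particular, $u=\rho+1$ gives their total.

To select the $r$th near low occurrence, let $r'$ be $r$ plus the value of (\ref{eq:cand}) for $u=\ell$. We binary search for the least $d\equiv a \pmod p$ with $G(R,d)\ge r'$. We then select rank $r'-G(R,d-p)$ in the rectangle of run ends with root $R$ and $D\ge d$. If this returns $x$, then $x-\theta-d$ is an occurrence with the required extension.

Let $Y$ be the string of length $L$ with prefix $X$ and period $p$. An occurrence has extension $Y$ iff its reach is at least $L$. Otherwise its extension is smaller than $Y$ if it is low, and larger if it is high.

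For $\cnt(j)$ we compute the reach $u$ of $j$ with Lemma~\ref{lem:basic}(b). There are three cases.
\begin{itemize}
\item If $u\ge L$, the answers are the number of low occurrences of reach below $L$, and $m$ minus the number of high ones of reach below $L$.
\item If $u<L$ and $j$ is low, we count the low occurrences of reach below $u$. We add those of reach $u$ whose right context, cut to $L-u$ symbols, is smaller than $T[j+u,j+L)$ (for the second answer, smaller or equal).
\item If $u<L$ and $j$ is high, the symmetric computation counts the larger, and the larger or equal, extensions. We subtract them from $m$.
\end{itemize}

For $\pick(r)$, if rank $r$ falls among the near low or the near high occurrences, we select it there. Otherwise it belongs to a far occurrence, whose extension is $Y$. Moving a far occurrence to the right by a suitable multiple of $p$ gives a near occurrence with reach in $(\rho-p,\rho]$. Its extension is also $Y$, because $\rho-p\ge L$. So the last near low occurrence or the first near high one has extension $Y$. We select those that exist and return one with reach at least $L$.

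\section{Analysis}

\subsection{Space}

Lemmas~\ref{lem:basic} and \ref{lem:copies} use $O(b)$ words, and Lemma~\ref{lem:store} uses $O(b)$ expected words. Each level has $O(b)$ zones of length $O(\tau)$, which do not depend on the marks. A zone contains $O(1)$ run starts and run ends, and $O(1)$ marks in expectation. The expected number of points over all levels is therefore $O(b\lg n)$. By Markov's inequality we can fix the marks so that both expected bounds hold, up to constant factors.

The unary counts then take $O(b\lg n)$ bits. A grid of Section~\ref{sec:structure} with $N$ points takes $O((N/K)\lg n)=O(N/\lg n)$ words, so all the grids take $O(b)$ words together. Grids with $N\le K$ store nothing, and their $N$ is read from the unary counts. We keep a sorted directory of the other grids only, so there is no additive term per level even if $b<\lg n$.

\subsection{Time}

The grids of Section~\ref{sec:structure} have $t_c=O(H\lg^2n)$, $t_p=O(H\lg^3n)$ and, by Lemma~\ref{lem:copies}, $t_w=O(H^{4+\epsilon}\lg^4n)$. Since $H\ge\lg n$, a grid query costs
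\[ O\bigl(H\lg^{10}n\,(\lg\lg n)^3+H^{4+\epsilon}\lg^7n\bigr)=O(H^{4+\epsilon}\lg^7n). \]
There are $O(\lg n)$ rounds. In each, $\cnt$ makes $O(1)$ grid queries, $\pick$ makes $O(\lg n)$, and the remaining work is $O(H\lg^3n)$.

Randomness is used only during construction. Each random choice succeeds with constant probability and can be checked in time polynomial in $n$.

\begin{theorem}\label{thm:main}
Let $T[0,n)$ have a macro scheme with $b$ phrases and height $h$, and let $H=h+\lg n$. There is a structure of $O(b)$ words that returns any $\SA[i]$ in time $O(H^{4+\epsilon}\lg^9n)$ and any $\ISA[j]$ in time $O(H^{4+\epsilon}\lg^8n)$, for any constant $\epsilon>0$. Queries are deterministic, their times are worst-case, and they use $H^{O(1)}$ words of temporary space. The structure is built in expected time polynomial in $n$.
\end{theorem}

\section{Grammars and LZ-End Parses}

Theorem~\ref{thm:main} applies directly to parses of polylogarithmic height. We now bring the other formats to that form.

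\paragraph*{Grammars}
A run-length grammar has rules $A\to a$, $A\to BC$ and $A\to B^u$, each of constant size; longer right-hand sides can be split with a constant factor in size. Any such grammar of size $g$ has an equivalent one of size $O(g)$ and height $O(\lg n)$ \cite{NOU22}. This gives a scheme of logarithmic height, as observed by Bannai et al.\ \cite{BFHMP24}. We recall the argument.

In the parse tree, expand only the leftmost occurrence of each nonterminal, and make the others leaves that copy it. Under a rule $A\to B^u$, merge the last $u-1$ children into one leaf, whose shift is minus the length of $B$. The $O(g)$ leaves are the phrases. A jump from a merged leaf lands in the first child $B$, and a jump from a leaf $B$ lands in the expanded occurrence of $B$. So within two jumps, the parent of the current leaf becomes a nonterminal of smaller height. Hence $h=O(\lg n)$.

\begin{theorem}\label{thm:grammar}
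Let $T[0,n)$ be generated by a grammar or run-length grammar of size $g$. There is a structure of $O(g)$ words that returns any cell of $\SA$ in time $O(\lg^{13+\epsilon}n)$ and any cell of $\ISA$ in time $O(\lg^{12+\epsilon}n)$, for any constant $\epsilon>0$.
\end{theorem}

\paragraph*{LZ-End}
An LZ-End parse \cite{KN13}, greedy or not, is a macro scheme in which every source ends where an earlier phrase ends. (If phrases carry a trailing symbol, we split it off.) Its height can be large. Kempa and Saha \cite{KS22} speed up access with sampled shortcuts, and Boneh and Gawrychowski \cite{BG26} choose the samples from layers of a forest on the phrases. We use such a forest, with shortcuts that can be written as ordinary phrases.

\begin{lemma}\label{lem:lzend}
An LZ-End parse with $z_e$ phrases can be turned into a macro scheme with at most $3z_e$ phrases and height $O(\lg^3n)$.
\end{lemma}
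\begin{proof}
Say that $q$ in a phrase $[s,e)$ is in \emph{band} $k$ if $2^k\le e-q<2^{k+1}$. There are $\mu=\lfloor\lg n\rfloor+1$ bands. Since $e+\Delta$ is a phrase end, $\src$ never increases the distance to the end of the current phrase, and so never increases the band.

For each $k$ we build a forest on the phrases of length at least $2^k$. The parent of a copy is the phrase of length at least $2^k$ whose end lies in $(e+\Delta-2^k,e+\Delta]$, if there is one; there cannot be two. If $q$ and $\src(q)$ are both in band $k$, then $\src(q)$ lies in the parent of the phrase of $q$.

Choose $a\in[0,\mu)$ so that at most $z_e/\mu$ nodes have a depth of the form $a+\mu i$, and call $i$ the \emph{index} of such a node. For $i\ge1$, let $\low(i)$ be the largest power of two dividing $i$. The \emph{target} of the node is its ancestor of index $i-\low(i)$. Consider the band-$k$ positions of the node whose chains stay in band $k$ up to and including the target. They all traverse the same phrases, so they form an intersection of shifted intervals and undergo the same total shift. We make this interval, if nonempty, a new phrase with that shift. The other positions keep their shifts. Over all bands, this adds at most $2\mu\cdot z_e/\mu$ phrases.

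A new chain is a subsequence of an original one. Follow it while it stays in band $k$, with bands defined by the original parse. Within $\mu$ steps it leaves the band or reaches an indexed node. At index $i\ge1$ it either takes the shortcut or \emph{fails}. After failing, it leaves the band or reaches index $i-1$ within $\mu$ steps.

A failure means that the chain leaves the band before reaching the target. All its later indexes then lie in $(i-\low(i),i)$ and have a smaller $\low$, so there are $O(\lg n)$ failures. Each shortcut increases $\low$ or reaches index $0$, so there are $O(\lg n)$ shortcuts in a row. From index $0$, at most $\mu$ steps remain in the band. The chain thus takes $O(\lg^2n)$ steps per band.
\end{proof}

\begin{theorem}\label{thm:lzend}
Let $T[0,n)$ have an LZ-End parse with $z_e$ phrases. There is a structure of $O(z_e)$ words that returns any cell of $\SA$ in time $O(\lg^{21+\epsilon}n)$ and any cell of $\ISA$ in time $O(\lg^{20+\epsilon}n)$, for any constant $\epsilon>0$.
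\end{theorem}

\paragraph*{Suffix trees}
Standard reductions give more queries with no further space. An entry of the Burrows--Wheeler transform or of the longest common prefix array takes $O(1)$ cells of $\SA$ and Lemma~\ref{lem:basic}. For the suffix tree, represent a node by its interval of $\SA$. The string depth of an internal node is the length of the common prefix of its first and last suffixes. The interval of any text fragment, possibly followed by one more symbol, is found by binary search with $O(\lg n)$ cells of $\SA$. This gives the child by a symbol, the suffix link and the lowest common ancestor. It also gives the parent, whose string depth is the larger of the common prefix lengths with the suffixes adjacent to the interval.

\section{Conclusions}

Suffix array and inverse suffix array queries can be answered in polylogarithmic time within space proportional to any grammar, run-length grammar, LZ-End parse, or macro scheme of polylogarithmic height. For these formats, the suffix array thus takes asymptotically no more space than the compressed text. The weighted grid introduced for counting still works when its points are recomputed from $O(1)$ bits each.

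\paragraph*{Future work}
Our exponents are far above those of the $\delta$-SA and the lower bound, and we do not claim that the index is practical. Much of the cost comes from the cubic term in Lemma~\ref{lem:invert}. We have also not given a construction in time close to the compressed size. Finally, our theorem gives no polylogarithmic bound for Lempel--Ziv parses of unrestricted height, for which even access in linear space and polylogarithmic time is open \cite{BG26}. Any method that lowers the height of such a parse now carries over to the suffix array.

\appendix

\section{Proof of Lemma~\ref{lem:invert}}\label{app:invert}

Let $t=K\lceil\lg K\rceil$. If $N<t^3$ we store nothing and evaluate $f$ everywhere. Otherwise we make $N$ prime, at most doubling it, by adding fixed points to $f$. Let $m=\lfloor N/(4tK)\rfloor\ge1$.

A \emph{table} uses independent functions $r_1,\ldots,r_{t-1}$, each a uniformly random affine map modulo $N$, and $m$ independent uniform starts $x_{i,1}$. Chain $i$ continues with $x_{i,j+1}=r_j(f(x_{i,j}))$, and its \emph{end} is $f(x_{i,t})$. Two chains \emph{merge} if their values of $f$ agree at the same step, which happens iff their ends agree. We store the functions and, sorted by end, the start and end of each chain that merges with no other. An element is \emph{covered} if it lies on a stored chain.

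Each chain is a sequence of independent uniform values. By pairwise independence, two chains are distributed as independent such sequences up to and including the step where they first merge. If we continue the second with fresh uniform values after that step, it becomes independent of the first. Hence, given all of chain $i$, another chain merges with it or visits a fixed element $x$ with probability at most $t(K+1)/N$.

Now condition on $x_{i,j}=x$, an event of probability $1/N$. Chain $i$ visits $x$ at another step with probability at most $t/N$. So with probability at least $1-mt(K+1)/N\ge1/2$, chain $i$ is stored and this is the only visit to $x$ in the table. These events are disjoint for different $(i,j)$. Thus $x$ is covered with probability at least $mt/(2N)\ge1/(16K)$.

With $16t$ independent tables, $x$ remains uncovered with probability at most $e^{-t/K}\le1/K$. We fix tables that leave at most $2N/K$ elements uncovered, and store those elements sorted by $f$. The space is $O(t(m+t)+N/K)=O(N/K)$ words.

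Given $y$, we look it up among the uncovered elements. Then, for each table and each step $j$, we compute the end of a chain whose value of $f$ at step $j$ is $y$. If that end is stored, we replay its chain to step $j$, and report the element reached if $f$ maps it to $y$. Every covered preimage is found in this way, and we remove duplicates by sorting. There are $O(t^2)$ trials, each of cost $O(t\cdot t_f)$. \qed

\section{Proof of Lemma~\ref{lem:marks}}\label{app:marks}

We use iterated random minimizers. Near periodic regions we give priority to the strings that just break the period, as Kempa and Kociumaka do \cite{KK19}.

Call a string of length $\eta$ \emph{aperiodic} if it has no period at most $\eta/4$. An aperiodic string of length $\eta\ge4$ is \emph{critical} if deleting its first or its last symbol leaves a string with a period at most $\eta/4$. For each power of two $\eta$, we order the distinct aperiodic substrings of length $\eta$ of the padded text. The critical ones come first, and the rest follow in uniformly random order.

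We give every aperiodic substring $U$ of length $2^k$ a \emph{pin}, which is one of its positions. For $k=0$ there is only one choice. For $k>0$, call the substrings of $U$ of length $\eta=2^{k-1}$ its \emph{halves}, at all $\eta+1$ offsets. Some half is aperiodic, since otherwise the overlap rule would give $U$ a period at most $\eta/4$. We \emph{choose} the smallest aperiodic half, leftmost in case of ties, and $U$ inherits its pin. The set $M_k$ consists of the text positions of the pins of all aperiodic fragments of length $\tau=2^k$.

Clearly $M_0=\mathbb Z$ and $M_{k+1}\subseteq M_k$. Property (a) holds because a fragment contains its pin. For (b), no fragment of length $\tau$ inside $[i,j)$ is aperiodic, and the overlap rule applies to consecutive ones.

For (c), consider the bi-infinite repetition of the primitive string $T[x,x+p)$. Its fragments of length $\tau\ge2p$ have smallest period $p>\tau/4$, so they are aperiodic. Since $\tau/2\ge p$, they all have the same $p$ distinct halves, each occurring once every $p$ positions. They therefore all choose the same string, and their pins lie in one residue class modulo $p$. The set of pins is invariant under shifts by $p$, so it is the whole class. We designate as the root the rotation starting at those positions. The fragments of length $\tau$ that contain $x$ are the same in $T$ as in the repetition, which proves (c).

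For (d), we may assume $\eta=\tau/2\ge4$. Each mark in the given interval is the pin of a chosen half, and this half starts in a fixed interval of length $O(\eta)$. We bound the expected number of such starts.

First consider critical halves. Suppose two start at $y<y'\le y+\eta/4$, and both are critical because of their first symbol. Then $T[y+1,y+\eta)$ and $T[y'+1,y'+\eta)$ share at least $3\eta/4-1\ge\eta/2$ positions. By the overlap rule, $T[y',y'+\eta)$ has a period at most $\eta/4$, a contradiction. The case of the last symbol is symmetric. So only $O(1)$ of the starts are critical.

Now suppose a fragment chooses a noncritical half starting at $y$. Then it has no critical half. All its halves are therefore aperiodic, since an aperiodic half adjacent to one that is not would be critical. Their starts include $[y,y+\eta/4]$ or $[y-\eta/4,y]$. The halves starting in that range are distinct, because two equal ones would have a period at most $\eta/4$. Thus $y$ holds the smallest of $\eta/4+1$ distinct noncritical strings, in one of two fixed ranges. This has probability less than $8/\eta$. Summing over the $O(\eta)$ values of $y$ proves (d). \qed

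\end{document}
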